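\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Zn}{\mathcal{Z}_n}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SpT}{\Sp_{T(n)}}
\newcommand{\SpK}{\Sp_{K(n)}}
\newcommand{\Palg}{\mathrm{Pic}^{\mathrm{alg}}_n}
\DeclareMathOperator{\Pic}{Pic}
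\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\colim}{colim}

\title{On the Image of the Telescopic Picard Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the map $\Pic(\SpT)\to\Pic(\SpK)$ is not surjective at any prime $p$ and any height $n\ge 2$. No non-zero power of the determinant sphere, or of the Gross--Hopkins dual, lifts to an invertible $T(n)$-local spectrum. At odd primes, every invertible $T(n)$-local spectrum has the Morava module of a $p$-adic sphere, so at large primes the image is exactly the subgroup constructed by Keidar. We also determine the Morava modules that occur at $p=2$, up to a factor of two at height two.

The proof sends the logarithm of a hypothetical lift to the topological cyclic homology of a finite ring spectrum, and evaluates it there at a point of characteristic zero.
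\end{abstract}

\tableofcontents

\section{Introduction}
All categories in this paper are $\infty$-categories.

\subsection{Background and overview}

\subsubsection*{The $K(n)$-local Picard group}
Each height $n$ has two monochromatic categories, $\SpK\subseteq\SpT$. They agree for $n\le1$, and Burklund, Hahn, Levy and Schlank showed that they differ for $n\ge2$ \cite{BHLS}. Localization gives a homomorphism
\[
\Pic(\SpT)\longrightarrow\Pic(\SpK).
\]
Its target has been studied since the work of Hopkins, Mahowald and Sadofsky \cite{HMS}, mainly through the map to the group $\Palg$ of invertible Morava modules. For $n\ge2$, Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} proved that
\[
\Palg\cong\Zn\oplus\Z_p\oplus(\Z/2)^{e(n,p)},\qquad \Zn=\lim_k\Z/p^k(2p^n-2).
\]
Here $e(n,p)=0$ for odd $p$, $e(n,2)=2$ for $n\ge3$, and $e(2,2)=3$. The summand $\Zn$ consists of the $p$-adic spheres. The summand $\Z_p$ comes from the determinant sphere, which appears in Gross--Hopkins duality \cite{HG,Wes,BBGS}.

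\subsubsection*{The telescopic Picard group}
Carmeli, Schlank and Yanovski lifted the abelian Galois extensions of the $K(n)$-local sphere, and used them to construct torsion elements of $\Pic(\SpT)$ \cite{CSY}. Keidar lifted the whole group $\Zn$ \cite[Theorem A]{Kei}. It is announced in \cite[\S1.5]{BHLS} that the kernel of the localization map is infinite for $n\ge 2$.

These results leave open whether the second copy of $\Z_p$ lifts. The determinant sphere is defined by descent along the cyclotomic tower, and this tower exists $T(n)$-locally. The failure of hyperdescent found in \cite{BHLS} breaks that construction, but does not exclude a different one. We show that no lift exists.

\begin{alphThm}[Theorem \ref{thm:image}]\label{thmA}
Let $n\ge2$. The image of $\Pic(\SpT)\to\Palg$ is
\begin{enumerate}
\item $\Zn$, if $p$ is odd;
\item $\Zn\oplus(\Z/2)^2$, if $p=2$ and $n\ge3$;
\item a group between $\Zn\oplus(\Z/2)^2$ and $\Zn\oplus(\Z/2)^3$, if $p=n=2$.
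\end{enumerate}
\end{alphThm}

At an odd prime, an invertible $T(n)$-local spectrum therefore has a well-defined degree in $\Zn$, and the degree determines its Morava module.

\begin{alphThm}[Corollary \ref{cor:main}]\label{thmB}
Let $n\ge2$ and let $p$ be any prime.
\begin{enumerate}
\item No non-zero tensor power of the determinant sphere, or of the Gross--Hopkins dual of the sphere, is the $K(n)$-localization of a dualizable $T(n)$-local spectrum.
\item If $2p-2>\max\{n^2-1,2n\}$, then the image of $\Pic(\SpT)$ in $\Pic(\SpK)$ is exactly $\Zn$, and the cokernel is $\Z_p$.
\end{enumerate}
\end{alphThm}

We do not compute the kernel of the localization map. At small primes, we also leave open which exotic $K(n)$-local elements lift.

\subsection{Methods}

\subsubsection*{The counterexample to the telescope conjecture}
Let $\Z$ act on $B=\mathrm{BP}\langle n-1\rangle$ by Adams operations. Following \cite{BHLS}, we study the coassembly map
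\[
\TC(B^{h\Z})\longrightarrow\TC(B)^{h\Z}.
\]
By cyclotomic redshift \cite{BMCSY}, and after an unramified extension, a determinant sphere becomes over the target the twist by a character of $\Z$ of infinite order. We show that this twist does not descend to the source.

The closest earlier result is \cite[Theorem D]{BHLS}. At height two and for $p\ge7$, it shows that the fundamental class of $B\Z$ is not hit modulo $(p,v_1)$, once $\Z$ is replaced by a small enough subgroup. The comparison with the trivial action in \cite{BHLS} holds modulo a fixed finite complex, on a subgroup depending on that complex. Our character becomes trivial under these reductions. We therefore fix the subgroup and let the complex grow.

\subsubsection*{Logarithms and poles}
To an invertible object $P$ we attach classes $e_j$ of degree $-1$, with coefficients in finite complexes whose dimension is linear in $j$. They play the role of $P^{q^j}-1$, where $q$ is a power of $p$. The sequence $e_j/q^j$ should be thought of as converging to $\log P$. This is an elementary form of the linearization of Mathew and Stojanoska \cite{MS}.

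The Lichtenbaum--Quillen property of $B^{h\Z}$ implies that $e_j$ has a pole along $v_n=0$ of order at most linear in $j$. This is an analogue of overconvergence in the sense of Cherbonnier and Colmez \cite{CC}.

\subsubsection*{A trace of characteristic zero}
Starting from the calculations of Hahn and Wilson \cite{HW}, we construct a circle-equivariant trace on $\THH(B)$. It takes values in a discrete valuation ring $\cO$ of characteristic zero, in which the valuation of $v_n$ is very small compared to that of $p$. The logarithm converges there in spite of its poles.

The main point is that a trace of this kind exists already on a quotient $B'$ of $B$ with finite homotopy. This is in the spirit of the crystallinity theorems of Hahn, Levy and Senger \cite{HLS}. A subgroup of finite index acts trivially on the map $B\to B'$. For a trivial action, the Hochschild homology of the fixed points splits into weights, and the part of weight $i$ is killed by the Euler class $[i](t)$. As $\cO$ is a domain, the logarithm vanishes in each weight. The sum over all weights is a non-zero multiple of the logarithm of the character, which is a contradiction.

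\subsection{Organization}
Section \ref{sec:log} constructs the classes $e_j$, and Section \ref{sec:poles} bounds their poles. Section \ref{sec:trace} constructs the trace. Section \ref{sec:K} recalls the input from algebraic $K$-theory and transports the classes $e_j$ to topological cyclic homology. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:pic}.

\subsection{Conventions}
\begin{enumerate}
\item We fix a prime $p$ and a height $n\ge2$. Spectra are $p$-local, $L$ denotes $T(n)$-localization, and $\ord$ is the $p$-adic valuation.
\item Absolute $\THH$, $\TR$ and $\TC$ are $p$-completed. The category of $p$-complete spectra is $\Sp_p$.
\item We write $M=\mathrm{MU}_{(p)}$, $v_0=p$, and $v_1,v_2,\dots\in\pi_*M$ for the Hazewinkel generators.
\item The circle group is $\T$, and $C_i\subseteq\T$ is its subgroup of order $i$.
\item For $\theta\in1+2p\Z_p$, we write $\Sph(\theta)\in\Sp_p^{B\Z}$ for the sphere on which the generator acts by $\theta$.
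\item The projection to the fundamental class is $\varepsilon\colon\Sph^{B\Z}\to\Sigma^{-1}\Sph$.
\item A map between objects with units is \emph{unital} if it preserves the unit. It need not be multiplicative.
\end{enumerate}

\section{Logarithms of invertible objects}\label{sec:log}
In this section we linearize the large $p$-power tensor powers of an invertible object. We then compute the result for the twist by a character.

\subsection{Powers of a Moore spectrum}
By \cite[Theorem 1.4]{Bur}, there is a generalized Moore spectrum of type $n$,
\[
U=\Sph/(q,v_1^{i_1},\dots,v_{n-1}^{i_{n-1}}),\qquad q=p^e,
\]
with the structure of an $\E_3$-ring. We fix one. The fiber $I$ of $\Sph\to U$ is a connective finite spectrum. For a finite set $T$, define the $\E_3$-ring
\[
U_T=\lim_{\emptyset\ne S\subseteq T}U^{\otimes S}.
\]
As a spectrum it is the cofiber of $I^{\otimes T}\to\Sph$. This gives the following two facts.
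\begin{enumerate}
\item[(U1)] $U_T$ has a filtration with layers $I^{\otimes i}\otimes U$ for $0\le i<|T|$. Its identity is killed by $q^{|T|}$, and $\pi_0U_T=\Z/q^{|T|}$.
\item[(U2)] Restriction to subsets gives ring maps, and $U_{T\sqcup T'}\simeq U_T\times_{U_T\otimes U_{T'}}U_{T'}$ as rings. We write $\delta$ for the connecting map of this pullback.
\end{enumerate}
Let $[j]=\{1,\dots,j\}$, and let $[j]'=\{1',\dots,j'\}$ be a disjoint copy. For $j\ge2$ put
\[
W_j=U_{[j]\sqcup[\lfloor j/2\rfloor]'},\qquad l_j=j+\lfloor j/2\rfloor.
\]
There are restriction maps $W_{j+1}\to W_j$, and $\pi_0W_j=\Z/q^{l_j}$.

\subsection{Trivializations}
Let $\cC$ be a $p$-local stable presentably symmetric monoidal category, and let $P\in\Pic(\cC)$. For a finite spectrum $V$, write $\pi^\cC_*V=[\Sigma^*\mathbf 1,\mathbf 1\otimes V]$.

If $V$ is an $\E_3$-ring, a \emph{trivialization} of $P$ over $V$ is a class $f\in[\mathbf 1,P\otimes V]$ whose $V$-linear extension is an equivalence. Trivializations can be multiplied and pushed forward along ring maps. Two trivializations $f,f'$ of $P$ have a ratio $f/f'\in(\pi_0^\cC V)^\times$, and ratios are multiplicative because $V$ is homotopy commutative. By (U2), trivializations over $U_T$ and $U_{T'}$ glue to one over $U_{T\sqcup T'}$ if their ratio over $U_T\otimes U_{T'}$ is $1$.

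\begin{lemma}\label{lem:square}
Let $f$ be a trivialization over $U_{[j]}$ and let $1\le i\le j/2$. Let $f'$ be its restriction to $U_{[i]}$, regarded as a trivialization over $U_{[i]'}$. Then $g=f/f'\in\pi_0^\cC(U_{[j]}\otimes U_{[i]'})$ satisfies $(g-1)^2=0$.
\end{lemma}
\begin{proof}
If $S,S'\subseteq[j]$ are disjoint, then $f|_S$ and $f|_{S'}$ agree over $U_S\otimes U_{S'}$. Put $S_1=[i]$, $S_2=\{i+1,\dots,2i\}$ and $S_3=[j]\setminus S_1$. Identify $S_1$ and $S_2$ with $[i]'$. Pushing forward along the multiplication $U_{S_1}\otimes U_{S_2}\to U_{[i]'}$ shows that $f|_{S_2}$ is also identified with $f'$. Hence $g$ restricts to $1$ over both of the rings
\[
U_{S_1}\otimes U_{[i]'}\simeq U_{S_1}\otimes U_{S_2},\qquad U_{S_3}\otimes U_{[i]'}\simeq U_{S_3}\otimes U_{S_1}.
\]
By (U2) for $[j]=S_1\sqcup S_3$, the class $x=g-1$ has the form $\delta(y)$. The connecting map is linear, and $x$ acts as zero on its source. Thus $x^2=\delta(y)x=0$.
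\end{proof}

\begin{proposition}\label{prop:log}
Suppose that $P$ has a trivialization over $U_{[2]}$. Then there are trivializations $f_j$ of $P^{\otimes q^{j-2}}$ over $U_{[j]}$, for $j\ge2$, such that $f_{j+1}$ restricts to $f_j^q$. Let $g_j$ be the ratio of Lemma \ref{lem:square} for $f_j$ and $i=\lfloor j/2\rfloor$, and put
\[
e_j=\delta(g_j-1)\in\pi^\cC_{-1}W_j.
\]
Then $e_{j+1}$ restricts to $qe_j$.
\end{proposition}
\begin{proof}
Given $f_j$, apply Lemma \ref{lem:square} with $i=1$. The ratio is $1+x$ with $x^2=0$, and $qx=0$ since $U_{[1]'}=U$. So $(1+x)^q=1$. Therefore $f_j^q$ and $(f_j')^q$ glue, and we obtain $f_{j+1}$ by renaming $1'$ as $j+1$.

The class $g_{j+1}$ restricts to $g_j^q$, which equals $1+q(g_j-1)$ by Lemma \ref{lem:square}. The last claim follows from the naturality of $\delta$.
\end{proof}

We call $(e_j)$ a \emph{logarithm} of $P$. It depends on choices. A colimit-preserving symmetric monoidal functor carries a logarithm to a logarithm.

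\begin{lemma}\label{lem:character}
Let $(e_j)$ be a logarithm of $\Sph(\theta)\in\Sp_p^{B\Z}$, so that $e_j\in\pi_{-1}(\Sph^{B\Z}\otimes W_j)$. Then
\[
\varepsilon(e_j)=\pm(\theta^{q^{j-2}}-1)\quad\in\quad\pi_0W_j=\Z/q^{l_j}.
\]
\end{lemma}
\begin{proof}
Put $i=\lfloor j/2\rfloor$ and $\vartheta=\theta^{q^{j-2}}$. Map the pullback defining $W_j$ to the pullback of $\Z/q^j$ and $\Z/q^i$ over their derived tensor product over $\Z$. The latter pullback is $\Z/q^{j+i}$, and the map is an isomorphism on $\pi_0$. So we may compute with these rings.

Now $f_j$ is an invariant unit of $\Z/q^j$ twisted by $\vartheta$. Hence $\vartheta=1+cq^j$ for some $c\in\Z_p$. Multiplying $f_j$ by a constant does not change $g_j$, so we may assume that this unit is $1$. Model the two rings by exterior algebras with $d\alpha=q^j$ and $d\beta=q^i$, and let $\zeta$ be the fundamental cochain of $B\Z$. Up to a common choice of sign, the two trivializations are the cocycles $1+c\zeta\alpha$ and $1+cq^{j-i}\zeta\beta$. Their ratio is
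\[
1+c\zeta(\alpha-q^{j-i}\beta).
\]
The cycle $\alpha-q^{j-i}\beta$ generates $\mathrm{Tor}_1^{\Z}(\Z/q^j,\Z/q^i)$, and $\delta$ sends it to $\pm q^j$. Thus $\varepsilon(e_j)=\pm cq^j$.
\end{proof}

\section{Clearing poles}\label{sec:poles}
In this section we show how to evaluate a periodic homotopy class in an $M$-module that is not periodic. The cost is a power of $v_n$, and we bound this power.

\subsection{Tame spectra}
\begin{definition}
A spectrum has \emph{exponent at most $r$} if it is a retract of a spectrum with a filtration of length at most $r$ whose layers are $\F_p$-modules. A spectrum $Z$ is \emph{$r$-tame} if $\tau_{\ge-2}\mathrm{fib}(Z\to L_n^fZ)$ has exponent at most $r$.
\end{definition}

\begin{lemma}\label{lem:exponent}
Suppose that the homotopy of $F$ lies in $m$ consecutive degrees and that $p^l\cdot\mathrm{id}_F=0$. Then $F$ has exponent at most $m+l$.
\end{lemma}
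\begin{proof}
The fiber $J$ of $\Sph\to\Z_{(p)}$ is $1$-connective, so $J^{\otimes m}\otimes F\to F$ is null. Hence $F$ is a retract of $F\otimes\Sph/J^{\otimes m}$. It is also a retract of $F\otimes\Sph/p^l$, and so of $F\otimes\Sph/J^{\otimes m}\otimes\Sph/p^l$.

The last two factors have filtrations with layers $J^{\otimes a}\otimes\Z_{(p)}$ and $\Sph/p$. The tensor product filtration has length $m+l-1$, and its layers are modules over $\Z_{(p)}\otimes\Sph/p=\F_p$.
\end{proof}

\begin{proposition}\label{prop:tame}
Suppose that $X\otimes V$ is bounded above for every finite $V$ of type $n+1$. Then there is an integer $C\ge1$ such that $X\otimes W_j$ is $Cj$-tame for all $j\ge2$.
\end{proposition}
\begin{proof}
Let $G$ be the fiber of $X\to L_n^fX$, and let $u$ be a $v_n$-self-map of $U$. The spectrum $G\otimes U$ is built by extensions and a sequential colimit from desuspensions of $X\otimes U/u$. It is therefore bounded above, say by $d_0$.

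Let $d_1$ be the dimension of $I$. By (U1), the spectrum $G\otimes W_j$ is bounded above by $d_0+d_1l_j$, and its identity is killed by $q^{l_j}$. Both properties pass to its $(-2)$-connective cover. Since $l_j\le3j/2$, Lemma \ref{lem:exponent} applies.
\end{proof}

Note that $L_n^f(X\otimes W_j)=LX\otimes W_j$, because $W_j$ has type at least $n$.

\subsection{Evaluation}
Let $v\in\pi_*M$ be a homogeneous element of the ideal $(v_1,\dots,v_n)$. We will specify it in Section \ref{sec:trace}.

\begin{lemma}\label{lem:sharp}
Let $Z$ be $r$-tame, let $A$ be an $M$-module, and let $f\colon Z\to A$ be a map of spectra. There is a homomorphism
\[
f_r^\sharp\colon\pi_{-1}L_n^fZ\longrightarrow\pi_{2r|v|-1}A
\]
with the following properties.
\begin{enumerate}
\item It is natural for maps of $r$-tame spectra and for maps of $M$-modules.
\item $f^\sharp_{r+1}=v^2f^\sharp_r$.
\item It sends the image of $z\in\pi_{-1}Z$ to $v^{2r}f_*(z)$.
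\end{enumerate}
\end{lemma}
\begin{proof}
The image of $v$ in $\pi_*(\F_p\otimes M)$ is zero. Thus $v$ kills $[\Sigma^*F,A]$ when $F$ is an $\F_p$-module, and $v^r$ kills it when $F$ has exponent at most $r$.

Take $F=\tau_{\ge-2}\mathrm{fib}(Z\to L_n^fZ)$, and let $Z^\sharp$ be the cofiber of $F\to Z$. The map $Z^\sharp\to L_n^fZ$ has $(-3)$-truncated fiber, so it is an isomorphism on $\pi_{-1}$. The map $v^rf$ extends to a map $\tilde f$ out of $Z^\sharp$. Two extensions differ by a map out of $\Sigma F$, so $v^r\tilde f$ is well defined. Let $f_r^\sharp$ be its effect on $\pi_{-1}$. The three properties follow from this uniqueness and the functoriality of $Z^\sharp$.
\end{proof}

\section{A trace of characteristic zero}\label{sec:trace}
Let $B$ be the $\E_3$-$M$-algebra form of $\mathrm{BP}\langle n-1\rangle$ of \cite{HW}. In this section we construct a discrete valuation ring from $\THH(B/M)$. We then show that it receives a trace from a quotient of $B$ with finite homotopy.

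\subsection{Circle actions}
Let $\cD=\Mod_M^{B\T}$. We have $\pi_*M^{h\T}=\pi_*M[[t]]$ with $|t|=-2$. Homotopy fixed points identify $\cD$ with the symmetric monoidal category of $t$-complete $M^{h\T}$-modules \cite[\S7]{MNN}. The underlying module of $Z\in\cD$ is $Z^{h\T}/t$. We use three standard facts.
\begin{enumerate}
\item[(D1)] If the underlying module of $Z$ is free on even generators, then $Z$ is a sum of even shifts of the unit. Indeed, any basis lifts to $Z^{h\T}$.
\item[(D2)] The $i$-series $[i](t)$ acts as zero on an object induced from $C_i$. Indeed, it is the Euler class of a character that is trivial on $C_i$.
\item[(D3)] For a trivial square-zero extension of a commutative ring spectrum $A$ by a module $N$, the weight decomposition is
\[
\THH((A\oplus N)/A)\simeq A\oplus\bigoplus_{i\ge1}\Sigma^{-1}\mathrm{Ind}_{C_i}^{\T}(\Sigma N)^{\otimes i}.
\]
See for example \cite[\S4]{Ras}.
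\end{enumerate}

\subsection{The valuation ring}
From now on, $v$ is $v_n$ corrected by a polynomial in $v_1,\dots,v_{n-1}$ so that it vanishes in $\pi_*B$. Put $Q=\THH(B/M)$, an $\E_2$-algebra in $\cD$. By \cite[Theorems E and F]{HW},
\[
\pi_*Q=\Z_{(p)}[v_1,\dots,v_{n-1},w,w_2,w_3,\dots]
\]
is polynomial on even generators with $|w|=2p^n$. Moreover $\pi_*Q^{h\T}\cong\pi_*Q[[t]]$, and under this isomorphism $v=tw$.

\begin{proposition}\label{prop:dvr}
Let $d$ be a positive multiple of $p^n-1$, and put $D=dp^n$. There are an $\E_1$-algebra $\kk\in\cD$ and a unital map $Q\to\kk$ in $\cD$ such that $\cO=\pi_*\kk^{h\T}$ has the following properties.
\begin{enumerate}
\item $\cO$ is an even commutative domain, and each non-zero homogeneous element is a unit times a unique power of $t$. We write $\nu$ for the resulting valuation.
\item The map $\pi_*M\to\cO/t$ factors through $\F_p$.
\item $v_1=\dots=v_{n-1}=0$ in $\cO$, while $\nu(v)=1$ and $\nu(p)=D$.
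\item $\nu([i](t))\le1+D\ord(i)$ for all $i\ge1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Any quotient of an even $\E_2$-ring by a sequence of homogeneous elements admits the structure of an $\E_1$-algebra over that ring \cite{HWq}. Take the quotient of $Q^{h\T}[w^{-1}]$ by
\[
v_1,\dots,v_{n-1},\quad p-w^dt^D,\quad w_2,w_3,\dots,
\]
and complete it at $t$. This defines $\kk$. Modulo $t$ the sequence is regular, with quotient $\F_p[w^{\pm1}]$. Hence $\cO$ is even and $t$-complete, $t$ is a non-zero-divisor, and $\cO/t=\F_p[w^{\pm1}]$. The commutative ring $\pi_*Q^{h\T}[w^{-1}]$ has dense image in $\cO$. This proves (1) and (3). Part (2) holds because $\pi_*M\to\pi_*Q$ factors through $\pi_*B$.

For (4), write $[p](z)=\sum a_iz^i$. We have $a_1=p$. In $\cO$, the coefficient $a_i$ is divisible by $p$ for $i<p^n$, and $a_{p^n}$ is a unit multiple of $v$ modulo $p$. Every $a_i$ is divisible by $t$, by (2).

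Let $z\in\cO$ have degree $-2$ and valuation $m\ge1$. The terms with $i=1$ and $i=p^n$ have valuations $D+m$ and $1+p^nm$, and every other term has larger valuation than one of these. The two numbers are distinct, since $p^n-1$ divides $D$ and is greater than $1$. Thus $\nu([p](z))\le\nu(z)+D$. For $i$ prime to $p$, the series $[i]$ preserves valuations. The claim follows.
\end{proof}

We fix such a $\kk$ for the rest of this section.

\begin{lemma}\label{lem:alpha}
There are unital maps $\alpha_j\colon\kk\otimes W_j\to\kk\otimes\Sph/q^{l_j}$ in $\cD$, compatible with restriction from $j+1$ to $j$.
\end{lemma}
\begin{proof}
The unit of the ring $M\otimes U$ extends over $M/q$ and over each $M/v_a^{i_a}$. Multiplying the extensions gives a map
\[
M/q\otimes_MM/v_1^{i_1}\otimes_M\dots\otimes_MM/v_{n-1}^{i_{n-1}}\longrightarrow M\otimes U,
\]
which is an isomorphism on homotopy. As $v_1,\dots,v_{n-1}$ vanish in $\cO$, the unit of $\kk$ extends over each $M/v_a^{i_a}$ in $\cD$. Multiplying in $\kk$, we obtain a map $\kk\otimes U\to\kk\otimes\Sph/q$ under $\kk$.

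Fix an order on $\{1,1',2,2',\dots\}$, and apply this map to one tensor factor at a time. For each finite subset $T$, this gives a map of cubes
\[
\kk\otimes U^{\otimes S}\longrightarrow\kk\otimes(\Sph/q)^{\otimes S},\qquad S\subseteq T,
\]
compatible with passing to faces. Now take limits over $S\ne\emptyset$.
\end{proof}

\subsection{Passing to a finite quotient}
For even $|x|\ge0$, let $M[x]$ be the polynomial $\E_\infty$-$M$-algebra, graded by powers of $x$, as in \cite[\S2]{HW}.

\begin{proposition}\label{prop:crystalline}
Let $0\le a<n$ and $s=D+1$. There are an $\E_1$-$M$-algebra $R_a$ with underlying module $M/v_a^s$, and a unital map $\THH(R_a/M)\to\kk$ in $\cD$.
\end{proposition}
\begin{proof}
Take $|x|=|v_a|$. By \cite{HWq}, the quotient $M_x=M[x]/(x-v_a)$ is an $\E_1$-$M[x]$-algebra. The unit $M\to M_x$ is an equivalence. Let $M[y]\to M[x]$ send $y$ to $x^s$, and let $M_0$ be $M$ with $y$ acting by the augmentation. Put
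\[
R_a=M_x\otimes_{M[y]}M_0,\qquad N=\THH(M_x/M[x]),\qquad\Gamma=\THH(M_0/M[y]).
\]
There is a unital map $\THH(R_a/M)\to\THH(R_a/M[x])\simeq N\otimes_{M[y]}\Gamma$. We construct a unital map from its target to $\kk$.

\emph{The module $N$.} After base change along $M\to\Z_{(p)}$, the homotopy of $N$ is computed by $\mathrm{Tor}$ over an exterior algebra on a class of degree $|x|+1$. It is free of rank one in each degree $j(|x|+2)$, for $j\ge0$. Hence $N$ is a free $M$-module on generators in these degrees, the first of which is the unit.

The element $x$ acts as zero on $\pi_*(N\otimes_M\F_p)$. For $|x|>0$ this holds for degree reasons. For $|x|=0$ it holds because $M_x\otimes_M\F_p$ is the discrete commutative algebra $\F_p[x]/x$.

Let $H$ be the graded $\cO$-module of maps from $N$ to $\kk$ in $\cD$. By (D1), it is a product of shifts of $\cO$, and it contains a unital map $\lambda_0$. We have
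\[
H/tH=\mathrm{Hom}_{\pi_*M}(\pi_*N,\cO/t).
\]
By Proposition \ref{prop:dvr}(2), $x$ acts as zero on this quotient. Thus $xH\subseteq tH$.

\emph{The module $\Gamma$.} The grading by powers of $y$ splits $\Gamma$ as $\bigoplus_{j\ge0}\Gamma_j$. The same $\mathrm{Tor}$ calculation, together with (D1), shows that $\Gamma_j$ is an even shift of the unit of $\cD$. After choosing generators, the map $y\colon\Sigma^{|y|}\Gamma_{j-1}\to\Gamma_j$ is an element $c_j\in\pi_{-2}M^{h\T}$.

The cofiber of this map is the weight $j$ part of $\THH((M_0\otimes_{M[y]}M_0)/M)$. The graded algebra $M_0\otimes_{M[y]}M_0$ lives in weights $0$ and $1$, so it is a trivial square-zero extension. By (D3) and (D2), the cofiber is killed by $[j](t)$. Hence $c_j$ divides $[j](t)$, and Proposition \ref{prop:dvr}(4) gives
\[
\nu(c_1\cdots c_j)\le j+D\ord(j!)\le sj.
\]

\emph{The trace.} Since $\lambda_0x^{sj}\in t^{sj}H$ and $H$ is torsion-free, we may define
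\[
\lambda_j=\frac{\lambda_0x^{sj}}{c_1\cdots c_j}\in H.
\]
Together these give a map $N\otimes_M\Gamma=\bigoplus_jN\otimes_M\Gamma_j\to\kk$. The relations $\lambda_jx^s=c_{j+1}\lambda_{j+1}$ say that its composite with $x^s\otimes1-1\otimes y$ is null. It therefore extends to the cofiber $N\otimes_{M[y]}\Gamma$. The extension is unital because $\lambda_0$ is.
\end{proof}

\begin{corollary}\label{cor:trace}
There are a map of $\E_1$-rings $\rho\colon B\to B'$, with $\pi_*B'$ finite, and a unital $\T$-equivariant map $\THH(B')\to\kk$.
\end{corollary}
\begin{proof}
Put $B'=B\otimes_MR_0\otimes_M\dots\otimes_MR_{n-1}$. Its homotopy is $\pi_*B/(v_0^s,\dots,v_{n-1}^s)$, which is finite. Map $\THH(B')$ to
\[
\THH(B'/M)\simeq Q\otimes_M\THH(R_0/M)\otimes_M\dots\otimes_M\THH(R_{n-1}/M),
\]
map each factor to $\kk$, and multiply.
\end{proof}

\section{Algebraic $K$-theory and the determinant spheres}\label{sec:K}
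In this section we show that a lift of a determinant sphere would produce classes in topological cyclic homology whose images under coassembly form the logarithm of a character.

\subsection{Adams operations}
Let $E$ be Lubin--Tate theory of height $n-1$ over $\overline\F_p$. Let $\mu$ be the group of $(p^{n-1}-1)$-st roots of unity in its stabilizer group. We use the following results.

\begin{theorem}\label{thm:inputs}\
\begin{enumerate}
\item \cite[Theorem 5.4]{BHLS} The group $\Z$ acts on $B$ as an $\E_1\otimes\mathbb A_2$-ring, and the action is locally unipotent after $p$-completion. There is an equivariant equivalence of $\E_1$-rings $L_{T(n-1)}B\simeq E^{h(\mu\rtimes\widehat\Z)}$. Here $\widehat\Z$ lifts the absolute Galois group of $\F_p$, and the generator $\psi\in\Z$ acts on $E$ by a central element $\ell\in\Z_p^\times$ of infinite order.
\item \cite[Theorem G]{HW}, \cite[Theorem C]{BHLS} Let $V$ be finite of type $n+1$. Then $V\otimes\TR(B)$ is bounded, and so is $V\otimes\TR(B^{hp^k\Z})$ for all large $k$.
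\item \cite[Theorem A]{AK} The map $L_n^fK(B)\to L_nK(B)$ is an equivalence.
\item \cite{LMMT} The functor $LK$ inverts the maps of $\E_1$-rings that are $(T(n-1)\oplus T(n))$-equivalences.
\item \cite[Theorem B]{BMCSY} There is a $\Z_p^\times$-equivariant equivalence of commutative algebras
\[
LK\big(\Sph_{T(n-1)}[\omega^{(n-1)}_{p^\infty}]\big)\simeq LK(\Sph_{T(n-1)})[\omega^{(n)}_{p^\infty}].
\]
\end{enumerate}
\end{theorem}

By the thick subcategory theorem, the bound on $k$ in (2) can be chosen independently of $V$. Let $\mathbb W$ be the spherical Witt vectors of $\overline\F_p$, and let $\bar B$ be the $p$-completion of $B\otimes\mathbb W$. Put
\[
X_k=\TC(\bar B^{hp^k\Z}),\qquad Y=\TC(\bar B).
\]

\begin{lemma}\label{lem:bounded}
For all large $k$, the spectra $X_k$ and $Y^{hp^k\Z}$ satisfy the hypothesis of Proposition \ref{prop:tame}.
\end{lemma}
\begin{proof}
Let $A$ be $B$ or $B^{hp^k\Z}$, and let $\mathbb W_r$ be the spherical Witt vectors of $\F_{p^r}$. The cyclotomic spectrum $\THH(\mathbb W_r)$ is $\mathbb W_r$ with the trivial structure, except that its Frobenius is twisted by an automorphism $\varphi$. Write $\TR$ as an iterated pullback, and untwist its $i$-th factor by $\varphi^i$. This gives an equivalence of spectra
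\[
\TR(A\otimes\mathbb W_r)\simeq\TR(A)\otimes\mathbb W_r.
\]
Since $\TC$ is the fiber of a self-map of $\TR$, the spectra $V\otimes\TC(A\otimes\mathbb W_r)$ are bounded above uniformly in $r$. Modulo $p$, the functor $\TC$ preserves filtered colimits of uniformly bounded below cyclotomic spectra \cite[Theorem 2.7]{CMM}. So $V\otimes\TC(A\otimes\mathbb W)$ is bounded above. Taking fixed points by $p^k\Z$ preserves this property.
\end{proof}

These spectra do not come with commutative multiplications. We use instead the commutative algebras
\[
\cK_k=LK\big((E^{h\mu})^{hp^k\Z}\big),\qquad\cK=LK(E^{h\mu}).
\]
We will twice use the following observation. Suppose that $\Z$ acts on a spectrum $Z$, and that each homotopy class of $Z$ is $p$-power torsion and is fixed by some $p^k\Z$. Then
\begin{equation}\label{eq:colim}
\colim_kZ^{hp^k\Z}\xrightarrow{\ \sim\ }Z.
\end{equation}
Indeed, the invariants exhaust $\pi_*Z$. The transition maps on coinvariants are norms, which eventually kill each class.

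\begin{lemma}\label{lem:K}\
\begin{enumerate}
\item There are a map $\cK_k\to LX_k$ and an equivariant unital map $\cK\to LY$, compatible with coassembly.
\item The map $\colim_k\cK_k\to\cK$ is a $T(n)$-equivalence.
\item The spectrum $\cK$ is $K(n)$-local.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{thm:inputs}(1), we have $L_{T(n-1)}\bar B\simeq E^{h\mu}$ equivariantly. Both $\bar B$ and $E^{h\mu}$ are $T(n)$-acyclic. Theorem \ref{thm:inputs}(4) therefore identifies $\cK$ with $LK(\bar B)$, and $\cK_k$ with $LK(\bar B^{hp^k\Z})$. The cyclotomic trace gives (1).

By \eqref{eq:colim}, the map $\colim_k\bar B^{hp^k\Z}\to\bar B$ is an equivalence modulo $p$. Since $K$-theory preserves filtered colimits, Theorem \ref{thm:inputs}(4) gives (2).

Finally, $L_n^fK(\bar B)$ is a module over $L_n^fK(B)$. It is $L_n$-local by Theorem \ref{thm:inputs}(3), as $L_n$ is smashing. This gives (3).
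\end{proof}

\subsection{The determinant spheres}
Let $\Delta\subseteq\Z_p^\times$ be the torsion subgroup. Put
\[
R=\Sph_{K(n)}[\omega^{(n)}_{p^\infty}]^{h\Delta},
\]
a faithful Galois extension of $\Sph_{K(n)}$ with group $\Z_p^\times/\Delta\cong\Z_p$. At every positive height, the cyclotomic character restricts to the determinant on the automorphism group of the formal group \cite{Wes,CSY}.

\begin{lemma}\label{lem:roots}
There is a $\Z$-equivariant map of commutative algebras $R\to\cK$, where $\psi$ acts on $R$ by a non-trivial element of $\Z_p^\times/\Delta$.
\end{lemma}
\begin{proof}
The ring $E$ is a free $E^{h\mu}$-module on $|\mu|$ even generators, and $E\otimes_{E^{h\mu}}E\simeq\prod_\mu E$. The two composites of restriction and transfer on $K$-theory are therefore $|\mu|$ and $\sum_{g\in\mu}g$. Since $|\mu|$ is prime to $p$, we get $\cK\simeq LK(E)^{h\mu}$.

The map $\Sph_{T(n-1)}[\omega^{(n-1)}_{p^\infty}]\to E$ is equivariant for $\mu\times\Z$, acting on the source through the determinant. The $\cK$-module $LK(E)$ is $K(n)$-local. So Theorem \ref{thm:inputs}(5) gives an equivariant map $\Sph_{K(n)}[\omega^{(n)}_{p^\infty}]\to LK(E)$. The group $\mu$ acts on the source through $\Delta$, and $\psi$ acts by $\ell^{\pm(n-1)}$, which has infinite order. Restrict this map to $R$ and take $\mu$-fixed points in the target.
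\end{proof}

Choose a topological generator $\gamma$ of $\Z_p^\times/\Delta$ such that $\psi$ acts by $\gamma^{p^h}$ for some $h\ge0$. For $\theta\in1+2p\Z_p$, define the $K(n)$-local spectrum
\[
\Sph\langle\theta\rangle=(R\otimes\Sph(\theta))^{h\Z},
\]
where the tensor product is $K(n)$-localized and $\Z$ acts on $R$ through $\gamma$. The natural equivariant map
\begin{equation}\label{eq:untwist}
R\otimes\Sph\langle\theta\rangle\longrightarrow R\otimes\Sph(\theta)
\end{equation}
is an equivalence. This can be checked modulo $p$, where $\Sph(\theta)$ has trivial action and the claim is that $R^{h\Z}=\Sph_{K(n)}$ \cite{DH}.

It follows that $\theta\mapsto\Sph\langle\theta\rangle$ is a homomorphism to $\Pic(\SpK)$. The Morava module of $\Sph\langle\theta\rangle$ is the twist by the character of the stabilizer group that factors through $\Z_p^\times/\Delta$ and sends $\gamma$ to $\theta$. These are the $p$-adic powers of the determinant sphere \cite{Wes,BBGS}.

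\begin{proposition}\label{prop:classes}
Suppose that $P\in\Pic(\SpT)$ localizes to $\Sph\langle\theta\rangle$. For every large $k$ there are classes
\[
e_j\in\pi_{-1}(LX_k\otimes W_j),\qquad e_j'\in\pi_{-1}(\Sph^{Bp^k\Z}\otimes W_j),\qquad j\ge2,
\]
with the following properties.
\begin{enumerate}
\item $e_{j+1}$ restricts to $qe_j$.
\item $e_j$ and $e_j'$ have the same image in $\pi_{-1}(LY^{hp^k\Z}\otimes W_j)$.
\item $\varepsilon(e_j')=\pm(\theta_0^{q^{j-2}}-1)$, where $\theta_0=\theta^{p^{h+k}}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Base change \eqref{eq:untwist} along $R\to\cK$. Since $\cK$ is $K(n)$-local, we obtain a $\Z$-equivariant equivalence of $\cK$-modules $\cK\otimes P\simeq\cK\otimes\Sph(\theta^{p^h})$. Thus $\cK_k\otimes P$ and $\Sph(\theta_0)$ glue to an invertible object $P_k$ of the pullback
\[
\cC_k=\Mod_{\cK_k}(\SpT)\times_{\Mod_{\cK}(\SpT^{Bp^k\Z})}\Sp_p^{Bp^k\Z}.
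\]
Both functors in this pullback are given by extension of scalars to $\cK$. The base change functor $\cC_k\to\cC_{k+1}$ sends $P_k$ to $P_{k+1}$.

We claim that $P_k$ has a trivialization over $V=U_{[2]}$ for large $k$. For $m\in\{0,\pm1\}$, the mapping spectrum from the unit to $P_k^m\otimes V$ is
\[
(\cK_k\otimes P^m\otimes V)\times_{(\cK\otimes P^m\otimes V)^{hp^k\Z}}(\Sph(\theta_0^m)\otimes V)^{hp^k\Z}.
\]
By Lemma \ref{lem:K}(2), the first term has colimit $\cK\otimes P^m\otimes V$ as $k$ grows. In particular, each homotopy class of this colimit is fixed by some $p^k\Z$. By \eqref{eq:colim}, the middle term has the same colimit, and the last term has colimit $V$.

The colimit of the pullbacks is therefore $V$, compatibly with products. Lift $1\in\pi_0V$ to a finite stage for $m=1$ and for $m=-1$. At a later stage the product of the two lifts is $1$, which proves the claim.

Proposition \ref{prop:log} now gives a logarithm of $P_k$. Let $e_j'$ be its projection to the last factor. Let $e_j$ be the image under $\cK_k\to LX_k$ of its projection to the first factor. Property (1) is Proposition \ref{prop:log}, property (2) follows from Lemma \ref{lem:K}(1), and property (3) is Lemma \ref{lem:character}.
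\end{proof}

\section{The image of the telescopic Picard group}\label{sec:pic}
We now evaluate the classes of Proposition \ref{prop:classes} using the trace of Section \ref{sec:trace}, and deduce the main theorems.

\subsection{The obstruction}
\begin{theorem}\label{thm:nolift}
If $\theta\in1+2p\Z_p$ and $\theta\ne1$, then $\Sph\langle\theta\rangle$ is not in the image of $\Pic(\SpT)$.
\end{theorem}
\begin{proof}
Suppose that it is. We make a sequence of choices, whose order matters.

\emph{Step 1: the constants.} Fix $k$ large enough for Lemma \ref{lem:bounded} and Proposition \ref{prop:classes}. Write $X=X_k$ and $G=p^k\Z$. By Proposition \ref{prop:tame}, there is a $C$ such that $X\otimes W_j$ and $Y^{hG}\otimes W_j$ are $Cj$-tame for all $j$.

Next choose $\kk$ as in Proposition \ref{prop:dvr}, with $D\ge4C+2$. Let $\rho\colon B\to B'$ be given by Corollary \ref{cor:trace}.

There are only finitely many homotopy classes of $\E_1$-ring maps $B\to B'$. Indeed, $B'$ has a finite Postnikov tower of square-zero extensions by finite modules. The lifts at each stage are controlled by Hochschild cohomology groups of $B$ with finite coefficients, and these are finite since $B$ has finite type. So $\rho$ is fixed up to homotopy by a subgroup $G'\subseteq G$ of some finite index $N$. As $G'\cong\Z$ is free, $\rho$ refines to a $G'$-equivariant map, with trivial action on $B'$.

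\emph{Step 2: the weight decomposition.} The unit of $\mathbb W$ has a retraction in $p$-complete spectra. Combining it with Corollary \ref{cor:trace} gives a unital $\T$-equivariant map $\THH(B'\otimes\mathbb W)\to\kk$. Put $\Theta=\THH(\Sph^{BG'})$. The ring map
\[
\bar B^{hG}\longrightarrow\bar B^{hG'}\longrightarrow B'\otimes\mathbb W\otimes\Sph^{BG'}
\]
then induces $F\colon X\to(\kk\otimes\Theta)^{h\T}$.

The $\E_1$-ring $\Sph^{BG'}$ is the trivial square-zero extension $\Sph\oplus\Sigma^{-1}\Sph$, being the Koszul dual of a free algebra on a class of degree zero. By (D3), we have $\Theta=\bigoplus_{i\ge0}\Theta_i$ after $p$-completion, where $\Theta_0$ is the unit and $\Theta_i$ is induced from $C_i$ for $i\ge1$.

Coassembly followed by $\varepsilon$ gives a $\T$-equivariant map $\bar\varepsilon\colon\Theta\to\Sigma^{-1}\Sph$, which vanishes on $\Theta_0$. By the naturality of coassembly, $\bar\varepsilon F$ factors as
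\[
X\longrightarrow Y^{hG}\xrightarrow{\ b\ }\Sigma^{-1}\kk^{h\T},
\]
where $b$ is the composite $Y^{hG}\to Y^{hG'}\to(\kk^{h\T})^{BG'}\to\Sigma^{-1}\kk^{h\T}$. The restriction of $b$ to $\Sph^{BG}$ is $N\varepsilon$ followed by the unit.

\emph{Step 3: evaluation.} Tensor $F$ with $W_j$ and apply the map $\alpha_j$ of Lemma \ref{lem:alpha}. This gives
\[
F_j\colon X\otimes W_j\longrightarrow(\kk\otimes\Theta\otimes\Sph/q^{l_j})^{h\T}\simeq\bigoplus_{i\ge0}(\kk\otimes\Theta_i\otimes\Sph/q^{l_j})^{h\T}.
\]
The sum on the right needs no completion. Indeed, $p$ is a unit times $t^D$ in $\cO$, so a single power of $t$ kills every summand.

Apply $(F_j)^\sharp_{Cj}$ to $e_j$, project to the $i$-th summand, and apply $\bar\varepsilon$. Since $\cO$ is even and $p$-torsion-free, we obtain elements
\[
\gamma_{i,j}\in\cO/q^{l_j},\qquad i\ge1,\ j\ge2,
\]
of the same degree as $v^{2Cj}$. They satisfy the following relations.
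\begin{enumerate}
\item[(a)] For each $j$, almost all $\gamma_{i,j}$ vanish, and $\sum_i\gamma_{i,j}=\pm Nv^{2Cj}(\theta_0^{q^{j-2}}-1)$.
\item[(b)] $[i](t)\gamma_{i,j}=0$.
\item[(c)] $\gamma_{i,j+1}\equiv qv^{2C}\gamma_{i,j}\pmod{q^{l_j}}$.
\end{enumerate}
The finiteness in (a) comes from the direct sum. By Step 2 and Lemma \ref{lem:sharp}(1), the sum in (a) can be computed from $b$ and the image of $e_j$ in $LY^{hG}\otimes W_j$. By Proposition \ref{prop:classes}(2), this image comes from the class $e'_j$, which exists before localization. Lemma \ref{lem:sharp}(3) and Proposition \ref{prop:classes}(3) then give the formula.

Relation (b) is (D2). Relation (c) follows from Proposition \ref{prop:classes}(1), the compatibility of the $\alpha_j$, and Lemma \ref{lem:sharp}(1) and (2).

\emph{Step 4: convergence.} Lift each $\gamma_{i,j}$ to a homogeneous element $\tilde\gamma_{i,j}\in\cO$, lifting zero to zero. Put
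\[
z_{i,j}=\frac{\tilde\gamma_{i,j}}{q^jv^{2Cj}}\in\cO[t^{-1}],\qquad m_j=\nu\Big(\frac{q^{l_j}}{q^jv^{2Cj}}\Big)=De\lfloor j/2\rfloor-2Cj.
\]
Since $D\ge4C+2$, we have $m_j\ge j-De$. Let $c=2De+2C$. Relations (c) and (b) give
\[
\nu(z_{i,j+1}-z_{i,j})\ge m_j-De-2C\ge j-c,\qquad\nu(z_{i,j})\ge m_j-\nu([i](t)).
\]
By Proposition \ref{prop:dvr}(4), the number $\nu([i](t))$ is finite. So for each fixed $i$, the second inequality shows that $z_{i,j}$ tends to zero as $j$ grows. The first inequality then shows that
\[
\nu(z_{i,j})\ge j-c\qquad\text{for all $i$ and $j$.}
\]
This bound is uniform in $i$. Summing over $i$ and using (a), we find that
\[
\nu\big(N(\theta_0^{q^{j-2}}-1)/q^j\big)\ge j-c\qquad\text{for all }j\ge2.
\]
The left side equals $D(\ord N+\ord(\theta_0-1)-2e)$. This is independent of $j$, and it is finite because $\theta_0\ne1$. We have reached a contradiction.
\end{proof}

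\begin{remark}
The argument does not apply to a $K(n)$-local invertible object. Such an object gives classes for $Y^{hG}$ only. On $Y^{hG}$ the sum in (a) is still defined, but its decomposition into weights is not.
\end{remark}

\subsection{Morava modules of invertible telescopic spectra}
We use the following facts from \cite[Theorem A and \S\S1.2, 2.2]{BSSW}.
\begin{enumerate}
\item[(P1)] The Morava modules of the $\Sph\langle\theta\rangle$ generate a subgroup of finite index in $\Palg/\Zn\cong\Z_p\oplus(\Z/2)^{e(n,p)}$.
\item[(P2)] For $p=2$, the twists by the quadratic characters of $\Z_2^\times$ give a subgroup $(\Z/2)^2$ of this quotient.
\item[(P3)] The kernel of $\Pic(\SpK)\to\Palg$ has finite exponent. The map is an isomorphism if $2p-2>\max\{n^2-1,2n\}$.
\end{enumerate}

\begin{theorem}\label{thm:image}
The image of $\Pic(\SpT)\to\Palg$ contains $\Zn$, and its quotient by $\Zn$ is finite. This quotient is trivial for odd $p$, is $(\Z/2)^2$ for $p=2$ and $n\ge3$, and is $(\Z/2)^2$ or $(\Z/2)^3$ for $p=n=2$.
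\end{theorem}
\begin{proof}
The image contains $\Zn$ by \cite[Theorem A]{Kei}. Suppose that the Morava module of some $P\in\Pic(\SpT)$ has infinite order modulo $\Zn$. Replace $P$ by a power, and multiply it by one of Keidar's elements. By (P1), we can arrange that it has the Morava module of $\Sph\langle\theta\rangle$ for some $\theta\ne1$. By (P3), a further power $P^{\otimes m}$ localizes to $\Sph\langle\theta^m\rangle$. As $1+2p\Z_p$ is torsion-free, this contradicts Theorem \ref{thm:nolift}. The quotient is therefore contained in $(\Z/2)^{e(n,p)}$.

Now let $p=2$. Each non-trivial quadratic character of $\Z_2^\times$ defines a faithful quadratic Galois extension of $\Sph_{T(n)}$ inside the cyclotomic tower. As in \cite[\S5.3]{CSY}, the cofiber of its unit is invertible, and its Morava module is the twist by that character. By (P2), the quotient contains $(\Z/2)^2$.
\end{proof}

\begin{corollary}\label{cor:main}
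No non-zero tensor power of the determinant sphere, or of the Gross--Hopkins dual, is the $K(n)$-localization of a dualizable $T(n)$-local spectrum. If $2p-2>\max\{n^2-1,2n\}$, there is an exact sequence
\[
\Pic(\SpT)\longrightarrow\Pic(\SpK)\longrightarrow\Z_p\longrightarrow0,
\]
and the image of the first map is $\Zn$.
\end{corollary}
\begin{proof}
By the nilpotence theorem, a $T(n)$-local ring spectrum with trivial $K(n)$-localization is zero \cite[\S5.1]{CSYa}. Applied to endomorphism rings, this shows that $K(n)$-localization is conservative on dualizable objects. Applied in turn to the cofiber of the evaluation map, it shows that a dualizable object with invertible localization is invertible.

The Morava module of the determinant sphere has infinite order modulo $\Zn$. That of the Gross--Hopkins dual differs from it by a suspension \cite{HG}. The first claim now follows from Theorem \ref{thm:image}. The second follows from Theorem \ref{thm:image} and (P3), since the inequality forces $p$ to be odd.
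\end{proof}

\end{document}
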